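\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\allowdisplaybreaks

\title[Non-uniqueness for generalized KdV]{Non-uniqueness of Kato's weak solutions for a generalized Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kato's smoothing estimate yields global weak solutions of generalized KdV equations with $L^2$ data, as subsequential limits of smooth or numerical solutions. We prove that these limits need not be unique. For $u_t+(u^3-u^5)_x+u_{xxx}=0$ and every $0\le s<1/4$, each datum in a dense subset of $H^s(\R)$ has a continuum of weak solutions. All of them satisfy the energy inequality and Kato's estimate, and all are limits of smooth solutions whose data converge in $H^s(\R)$. Uniqueness also fails for some smooth, compactly supported fluxes.
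\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness of real weak solutions to the Cauchy problem for the generalized Korteweg--de Vries equation
\begin{equation}\label{eq:main}
\begin{cases}
u_t+f(u)_x+u_{xxx}=0, & t>0,\ x\in\R,\\
u(0,x)=u_0(x), & x\in\R,
\end{cases}
\end{equation}
with $u_0\in L^2(\R)$. The flux $f$ is smooth and, for some $\beta\ne0$ and $0<\rho_0\le\infty$,
\begin{equation}\label{eq:flux}
f(u)=u^3+\beta u^5\ \text{ for } |u|<\rho_0,\qquad \sup f'<\infty,\qquad |f''(u)|\le C(1+|u|^3).
\end{equation}
The main example is $f(u)=u^3-u^5$. Compactly supported fluxes are also allowed, so growth at infinity plays no part in the phenomenon.

Equations of this form describe long waves in dispersive media. The fluxes $u^2$ and $u^3$ give the KdV and modified KdV equations, which are completely integrable. For an odd flux, the quintic term is the first correction to the modified equation.

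Kato \cite{Kato} and Kruzhkov and Faminskii \cite{KF} found that the $L^2$ norm of the datum controls $u_x$ in $L^2_{\rm loc}$ of space-time. Approximate solutions are therefore compact, and a subsequence converges to a global weak solution. This works for a wide class of fluxes \cite{Kato,GTV}. The same estimate gives convergence of numerical methods for $L^2$ data. Difference schemes are treated in \cite{AF,HKR}, and a Galerkin scheme in the work of Dutta, Koley and Risebro \cite{DKR}, which is our starting point.

Compactness does not tell us whether different subsequences have the same limit. Uniqueness is known when the data have some decay as $x\to+\infty$ \cite{Kato,KF,GT,GTV}. Without decay it is known for special fluxes. Zhou \cite{Zhou} proved it for KdV, and Klaus, Koch and Liu \cite{KKL} for the integrable Gardner equation in a Kato class; see also \cite{Ouyang}. The fixed point method \cite{KPV93} treats the flux $u^5$ in $L^2$ and the flux $u^3$ in $H^s$, $s\ge1/4$. Below $H^{1/4}$ the modified KdV flow is not uniformly continuous \cite{KPV01,CCT}. Nevertheless, the integrable method of \cite{KV} shows that it is continuous for all $s>-1/2$ \cite{HKV}. To our knowledge, the uniqueness of Kato's solutions for general smooth fluxes has remained open.

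Non-unique solutions of periodic equations of KdV type were constructed by Christ \cite{Christ} and, by convex integration, by Gismondi, Ma, Pathak and Radu \cite{GMPR}. Those are solutions in an extended sense, obtained as limits of solutions of forced equations.

We show that Kato's solutions are not unique. By Theorem~\ref{thm:main}, for every flux satisfying \eqref{eq:flux} and every $0\le s<1/4$, there is $u_0\in H^s$ whose smooth approximations in $H^s$ lead to a continuum of different limits. Thus the continuity of the modified KdV flow below $H^{1/4}$ is destroyed by an arbitrarily small quintic term, and this happens right up to the exponent where the fixed point theory begins.

The proof uses two mechanisms. First, a long wave train of frequency $M$ is modulationally unstable \cite{BF}. Although small in $H^s$, it amplifies a perturbation by any prescribed power of $M$ in a time that tends to zero with $1/M$. Second, the quintic term lets this train interact resonantly with four other wave packets and leave behind a low frequency wave, whose shape we can prescribe. We choose this wave to be the perturbation that a second train, of much lower frequency, will amplify. An infinite chain of such steps carries a disturbance from infinite frequency to a fixed scale in finite time. The used packets travel to the left, where a weighted form of Kato's estimate lets us ignore them.

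Several ingredients are borrowed. Schr\"odinger envelopes were used to prove ill-posedness in \cite{CCT}. The use of high order approximate solutions to follow an instability is due to Grenier \cite{Grenier}, and the collision is computed by resonant geometric optics, as in \cite{JMR}. For the Navier--Stokes equations, non-uniqueness has been linked to instability in \cite{JS,ABC} and obtained from a lacunary inverse cascade in \cite{CP}.

Section~\ref{sec:weak} defines the weak solutions and proves a one-sided stability estimate. Section~\ref{sec:approx} constructs one link of the chain, and Section~\ref{sec:non} joins the links and proves the theorem. Section~\ref{sec:num} draws a consequence for numerical schemes.

\section{Weak solutions}\label{sec:weak}

A \emph{smooth solution} is a solution in $C([0,\infty);H^k(\R))$ for every $k$. We use the following result of \cite{Kato}. If $f$ is smooth and $\limsup_{|u|\to\infty}f'(u)/u^4\le0$, then every datum in $\bigcap_kH^k$ has a unique smooth solution. It conserves the $L^2$ norm and depends continuously on the datum in $H^k$, $k\ge3$.

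Write $\Res(P)=P_t+f(P)_x+P_{xxx}$ for the residual of a smooth function $P$ with compact support in $x$. Let $u$ be a smooth solution, $v=u-P$, and let $\varphi(x)$ be bounded with bounded derivatives. Multiplying the equation for $v$ by $\varphi v$ and integrating by parts gives
\begin{multline}\label{eq:energy}
\frac12\frac{d}{dt}\int v^2\varphi+\frac32\int v_x^2\varphi'
=\frac12\int v^2\varphi'''+\int\varphi'\int_0^v f'(P+\xi)\,\xi\,d\xi\\
-\int\varphi P_x\bigl[f(P+v)-f(P)-f'(P)v\bigr]-\int\varphi v\,\Res(P).
\end{multline}
The inner integral is at most $\frac12v^2\sup f'$.

\subsection{Compactness}

\begin{definition}
A \emph{Kato solution} of \eqref{eq:main} is a weakly continuous function $u:[0,\infty)\to L^2(\R)$ with $u(0)=u_0$ that solves the equation in distributions and satisfies, for all $T>0$,
\begin{equation}\label{eq:kato}
\norm{u(T)}_{L^2}\le\norm{u_0}_{L^2},\qquad \sup_{y\in\R}\int_0^T\!\!\int_y^{y+1}u_x^2\,dx\,dt<\infty .
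\end{equation}
\end{definition}

These bounds imply $u\in L^6_{\rm loc}$, so $f(u)$ is locally integrable.

\begin{lemma}\label{lem:compact}
Let $u_j$ be smooth solutions with $u_j(0)\to u_0$ in $L^2$. A subsequence converges to a Kato solution with datum $u_0$. The convergence is strong in $L^2_{\rm loc}([0,\infty)\times\R)$, and weak in $L^2(\R)$ uniformly on bounded time intervals.
\end{lemma}

\begin{proof}
This is Kato's argument. Identity \eqref{eq:energy} with $P=0$ and $\varphi=\tanh(x-y)$ bounds the integral in \eqref{eq:kato} uniformly in $j$. For a bounded interval $I$, the inequality $\norm{u}_{L^6(I)}^6\le C\norm{u}_{L^2(I)}^4\norm{u}_{H^1(I)}^2$ bounds $u_j$ in $L^6((0,T)\times I)$. Hence $\partial_tu_j$ is bounded in $L^{6/5}(0,T;H^{-3}(I))$. The Aubin--Simon and Arzel\`a--Ascoli theorems give a subsequence converging as stated. It also converges in $L^5_{\rm loc}$, so $f(u_j)\to f(u)$ in $L^1_{\rm loc}$. The bounds \eqref{eq:kato} follow by lower semicontinuity.
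\end{proof}

\subsection{One-sided stability}

The next lemma needs only an $L^2$ bound on the part of the solution that lies far to the left.

\begin{lemma}\label{lem:stab}
For each $\rho\ge1$ there is $C_1=C_1(\rho,f)\ge1$ with the following property. Let $K\ge1$, $R\ge C_1K+50$, $h\le1$, and let $M$ be large in terms of $f,\rho,K,R$. Let $P$ be continuous on $[0,h]\times\R$, smooth in $x$, piecewise smooth in $t$, and supported in $|x|\le M^2$. Assume that $|P|\le\rho$, $|P_x|\le M^2$, and
\begin{equation}\label{eq:stabhyp}
\int_0^h\norm{PP_x}_{L^\infty}dt\le2K\log M,\qquad \int_0^h\norm{\Res(P)}_{L^2}dt\le M^{-R}.
\end{equation}
If $u$ is a smooth solution with $\norm{u(0)}_{L^2}\le\rho$ and $\norm{u(0)-P(0)}_{L^2(x>-2M^2)}\le2M^{-R}$, then
\[
\norm{u(h)-P(h)}_{L^2(x>-M^2)}\le M^{-R/2}.
\]
\end{lemma}

\begin{proof}
Fix a smooth $\varphi_0$ with $\varphi_0'>0$, equal to $e^x$ for $x\le0$ and to $2-1/x$ for large $x$. Take $\varphi(x)=\varphi_0(x+M^2)$ and put $E=\int v^2\varphi$, $D=\int v_x^2\varphi'$. Then $E(0)\le CM^{-2R}+\rho^2e^{-M^2}$ and $\varphi'+|\varphi'''|\le C\varphi$. On $I=[-M^2,M^2]$ we have $\varphi\ge1$ and $\varphi'\ge cM^{-4}$, so
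\[
\norm{v}_{L^\infty(I)}^2\le C\bigl(E+M^2E^{1/2}D^{1/2}\bigr).
\]
Since $f''(0)=0$, the bracket in \eqref{eq:energy} is bounded by $Cv^2(|P|+|v|+|v|^3)$. If $E\le1$, Young's inequality gives
\[
CM^2E\bigl(\norm{v}_{L^\infty(I)}+\norm{v}_{L^\infty(I)}^3\bigr)\le D+CM^{20}E^{3/2}.
\]
Thus, as long as $E\le M^{-40}$,
\[
E'\le C\bigl(1+\norm{PP_x}_{L^\infty}\bigr)E+C\norm{\Res(P)}_{L^2}E^{1/2}.
\]
Gronwall's inequality yields $E\le CM^{-2R+C_1K}\le M^{-R}$. By continuity this holds on all of $[0,h]$.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

In this section $f$ is the polynomial $u^3+\beta u^5$. Fix $0\le s<1/4$ and $0<\delta<1/100$ with $s\le\frac14-2\delta$. Put $K=240/\delta$ and, for a large frequency $M$,
\begin{equation}\label{eq:par}
Q=M^{\delta/10},\quad A=M^{-1/2+\delta},\quad \alpha=M^{-1/4+\delta},\quad \ell=Q/A,\quad \sigma=M^{-2}.
\end{equation}
The unstable train will have amplitude $A$ and length $\ell$, and the other four packets will have amplitude $\alpha$. Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

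Every estimate refers to a list of differential operators. We write $F=O(m)$ \emph{with respect to} these operators if each finite product of them, applied to $F$, is bounded pointwise by $C(\log M)^Cm$. Here $m$ may depend on the point. The constant may depend on the number of derivatives, on the number of iterations performed, and on the constants in the hypotheses, but not on $M$.

All equations will be solved by \emph{finitely many} steps of a fixed point iteration. Each step will reduce the $O$-bound for the difference of successive iterates by a fixed power of $M$. Since $O$-bounds control all derivatives, loss of derivatives does no harm. We call an error \emph{negligible} if it is $O(M^{-j})$, where $j$ can be prescribed in advance by taking enough steps. The numbers of steps are always fixed before $M$.

\subsection{Wave packets}

Let $n$ be a fixed nonzero real multiple of $M$, and put
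\[
\theta=nx+n^3t,\qquad y=x+3n^2t,\qquad D=n^{-1}\partial_y .
\]
Let $\psi(t,y)$ be a complex function. A \emph{form of charge $j$} is a constant coefficient polynomial in $n^{-2}$, $D^a\psi$ and $D^a\bar\psi$, $a\ge0$, in which each monomial has degree at least three in $(\psi,\bar\psi)$ and has $j$ more factors $\psi$ than $\bar\psi$. Given finitely many forms $Z_j$ of charge $j=3,5,\dots$, define the \emph{packet with envelope $\psi$} by
\[
\mathcal P_n(\psi)=2\re\Bigl(\psi e^{i\theta}+n^{-2}\sum_jZ_je^{ij\theta}\Bigr).
\]
The coefficient $F_j$ of $e^{ij\theta}$ in $f(\mathcal P_n(\psi))$ is a form of charge $j$, and it vanishes for even $j$. Moreover, $F_1=3|\psi|^2\psi$ up to terms of degree at least five. The coefficient of $e^{i\theta}$ in the residual is the left side of the \emph{envelope equation}
\begin{equation}\label{eq:env}
\psi_t+3in\psi_{yy}+\psi_{yyy}+n(i+D)F_1=0 .
\end{equation}

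\begin{lemma}\label{lem:packet}
The forms $Z_j$ can be chosen so that the following holds, with respect to $Q^{-2}\partial_y$. If $\psi=O(1)$ solves \eqref{eq:env} up to a negligible error, then the coefficients of $\Res(\mathcal P_n(\psi))$ are negligible.
\end{lemma}

\begin{proof}
For $j\ge3$, the coefficient of $e^{ij\theta}$ in the residual is $n$ times
\begin{equation}\label{eq:harm}
i(j-j^3)Z_j+\bigl[n^{-3}\partial_t+3(1-j^2)D+3ijD^2+D^3\bigr]Z_j+(ij+D)F_j .
\end{equation}
Up to a negligible error, we may evaluate $n^{-3}\partial_tZ_j$ by substituting
\[
n^{-3}\psi_t=-(3iD^2+D^3)\psi-n^{-2}(i+D)F_1 .
\]
Define the weight of a monomial as its number of operators $D$ plus its number of factors $n^{-2}$. The operator in square brackets raises weights, and the $F_j$ depend on the forms $Z$ only through $n^{-2}Z$. Set \eqref{eq:harm} equal to zero, solve for its first term, and iterate from $Z=0$. After $r$ steps, all monomials left in \eqref{eq:harm} have weight at least $r$. They are $O(M^{-r/2})$, because $Q^2/M\le M^{-1/2}$.
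\end{proof}

\subsection{Amplification}

Take $n=M$ and set
\[
S_*=(K-1)\log M,\qquad t_1=\frac{S_*}{3MA^2}=\tfrac13S_*M^{-2\delta}.
\]
We use the slow variables $S=3MA^2(t+t_1)$, $Y=Ay$ and $X=Y/Q$. Let $\varsigma(S)=M^{-K-1}e^S$, so that $\varsigma=\sigma$ at $t=0$.

\begin{lemma}\label{lem:amp}
For $0\le S\le S_*+1$ there are functions $\Psi(S,X)$ and $p(S,X,Y)$, supported in $|X|\le2$ and $2\pi$-periodic in $Y$, such that
\[
\psi_1=A\Psi\qquad\text{and}\qquad\wt\psi_1=A(\Psi+p)
\]
solve \eqref{eq:env} up to negligible errors. With respect to $\partial_S,\partial_X,\partial_Y$,
\begin{gather}
\Psi=\chi(X)e^{-iS\chi(X)^2}+O(Q^{-1}),\label{eq:Psi}\\
p=\varsigma(S)\bigl[(1-i)e^{-iS}\chi(2X)\cos Y+O(Q^{-1})\bigr],\qquad \int_0^{2\pi}p\,dY=O(\varsigma(S)^2).\label{eq:p}
\end{gather}
\end{lemma}

\begin{proof}
Treat $X$ and $Y$ as independent, so that $\partial_y=A(\partial_Y+Q^{-1}\partial_X)$. Since $A^2$ and $A/M$ are smaller than $Q^{-1}$, equation \eqref{eq:env} for $\psi=A\Phi$ becomes
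\begin{equation}\label{eq:nls}
\Phi_S+i(\Phi_{YY}+|\Phi|^2\Phi)=Q^{-1}\mathcal N(\Phi).
\end{equation}
Here $\mathcal N$ is a polynomial in $\Phi$, $\bar\Phi$ and their $X$ and $Y$ derivatives, with bounded coefficients and no constant term.

Let $\mathcal L$ be the linearization of the left side at its exact zero $\Psi_0=\chi e^{-iS\chi^2}$. Conjugating by $e^{-iS\chi^2}$ turns $\mathcal L$ into
\begin{equation}\label{eq:lin}
q\longmapsto q_S+i\bigl(q_{YY}+\chi(X)^2(q+\bar q)\bigr),
\end{equation}
in which $X$ is a parameter. On functions independent of $Y$, the propagator of \eqref{eq:lin} keeps the real part constant and grows linearly. On periodic functions, the energy estimate bounds the propagator from $S'$ to $S$ by $e^{S-S'}$ in each $H^k_Y$. By Duhamel's formula, derivatives in $X$ cost only powers of $1+S\le C\log M$. Let $\mathcal L^{-1}$ be the solution operator with zero data. It therefore preserves $O(1)$ on functions independent of $Y$, and it preserves $O(\varsigma)$ and $O(\varsigma^2)$ on periodic functions. It also preserves supports in $X$.

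Put $\Psi=\Psi_0+q$, with $q$ independent of $Y$. By \eqref{eq:nls}, $\mathcal Lq$ should equal $Q^{-1}\mathcal N(\Psi_0+q)$ plus terms at least quadratic in $q$. The iterates starting from $q=0$ are $O(Q^{-1})$, and each step gains $Q^{-1}$. This gives $\Psi$.

Subtracting the equations for $\Psi+p$ and $\Psi$ gives $\mathcal Lp=\mathcal Bp+\mathcal Q(p)$. Here $\mathcal B$ is a real-linear differential operator whose coefficients are $O(Q^{-1})$ and independent of $Y$, and $\mathcal Q$ is at least quadratic with coefficients $O(1)$. The function
\[
p_0=\varsigma(S)(1-i)e^{-iS}\chi(2X)\cos Y
\]
satisfies $\mathcal Lp_0=0$ by \eqref{eq:lin}, since $\chi(X)=1$ on its support. Iterate $p\mapsto p_0+\mathcal L^{-1}(\mathcal Bp+\mathcal Q(p))$ in the class $O(\varsigma)$. As $\varsigma\le Q^{-1}$, each step gains $Q^{-1}$. Finally, averaging in $Y$ annihilates $p_0$ and commutes with $\mathcal L^{-1}$ and $\mathcal B$. By induction, the mean of each iterate is $O(\varsigma^2)$.
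\end{proof}

\subsection{A five-wave resonance}

The integers $k^0=(1,5,-7,-8,9)$ have sum zero, and so do their cubes. We perturb them to remove all unwanted resonances. Let $\Lambda=\Z^5/\Z(1,1,1,1,1)$. Any four of the standard vectors $e_1,\dots,e_5$ form a basis of $\Lambda$.

\begin{lemma}\label{lem:res}
Arbitrarily close to $k^0$ there is $k\in\R^5$ with $k_1=1$ and $\sum k_i=\sum k_i^3=0$ such that
\[
\Omega_m=\sum_im_ik_i^3-(m\cdot k)^3,\qquad m\in\Lambda,
\]
vanishes only for $m=0$ and $m=\pm e_i$.
\end{lemma}

\begin{proof}
Consider the cubic $\mathcal C=\sum k_i^3$ on the complex hyperplane $\sum k_i=0$. At a critical point all $k_i^2$ are equal, which forces $k=0$ because five is odd. Hence $\mathcal C$ is irreducible, and its real zeros near $k^0$ form a three-dimensional manifold.

Suppose the polynomial $\Omega_m$ vanishes on a nonempty open part of this manifold. Then it is divisible by $\mathcal C$. Evaluation at $k=e_i-e_j$ gives $m_i-m_j=(m_i-m_j)^3$, so $|m_i-m_j|\le1$ for all $i,j$. Thus $m$ equals $0$, $\pm e_i$ or $\pm(e_i+e_j)$, $i\ne j$, in $\Lambda$. In the last case $\Omega_m=\mp3k_ik_j(k_i+k_j)$, which does not vanish at $k^0$. So for $m\ne0,\pm e_i$ the zero set of $\Omega_m$ is nowhere dense. Apply Baire's theorem, and normalize $k_1$ by homogeneity.
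\end{proof}

Fix such a $k$ within $10^{-3}$ of $k^0$. Let $\theta_i,y_i$ be the variables belonging to $n=k_iM$. With $\tau=M^2t$ and $c_i=3k_i^2\ge3$ we have
\[
y_i=x+c_i\tau,\qquad \theta_1+\dots+\theta_5=0 .
\]
We write $z_i=\mathcal P_{k_iM}(\psi_i)$ and $\zeta=\mathcal P_M(\wt\psi_1)-z_1$. The envelopes $\psi_1,\wt\psi_1$ are those of Lemma~\ref{lem:amp}, and $\psi_2,\dots,\psi_5$ are chosen next.

\subsection{The collision}

The following lemma converts the high frequency difference $\zeta$ into a prescribed low frequency difference $g_x$.

\begin{lemma}\label{lem:coll}
Let $w,g$ be real, smooth and supported in $[-Q,Q]$, with $w=O(1)$ and $g=O(M^{-6})$ with respect to $Q^{-1}\partial_x$. There are a time $t_2$ with $2\ell\le M^2t_2\le C\ell$, and functions $P,\wt P$ on $[-t_2,t_2]\times\R$, supported in $|x|\le C\ell$ and with negligible residuals, such that:
\begin{enumerate}
\item[(a)] At $t=-t_2$,
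\[
P=W_0+z_1+\dots+z_5,\qquad \wt P=P+\zeta .
\]
With respect to $Q^{-2}\partial_x$, we have $W_0=w+O(M^{-1})$ and $\psi_2,\dots,\psi_5=O(\alpha)$. The function $W_0$ vanishes for $x\ge3Q$, and these four envelopes are supported in $|y|\le20Q$.
\item[(b)] At $t=t_2$ and for $x\ge-Q$, we have $P=w$, and $\wt P-w-g_x$ is negligible.
\item[(c)] $P-w$ and $\wt P-w$ are $O(\alpha)$ with respect to $M^{-1}\partial_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the incoming packets.} The construction depends on a real function $a$, to be chosen in Step 6. We assume that $a=O(1)$ with respect to $Q^{-1}\partial_x$, and that $a$ is supported in $[-2Q,L]$, where $Q\le L\le2Q$. Fix a real $b\in C_c^\infty(-1,1)$ with $\int b=1$, and let $\gamma=1-c_3/c_2$. At $t=0$ prescribe
\[
\psi_2=\alpha b(Q^2y),\quad \psi_3=\alpha a(y/\gamma),\quad
\psi_4=\alpha e^{i(S_*+\pi/4)}\chi\Bigl(\frac y{10Q}\Bigr),\quad \psi_5=\alpha\chi\Bigl(\frac y{10Q}\Bigr).
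\]
For $|\tau|\le C\ell$, solve \eqref{eq:env} by integrating in time and iterating, with all spatial derivatives on the right side. Each step gains $\ell Q^4/M\le M^{-1/2}$. Each envelope keeps its support in $y$, is a polynomial in $t$, and changes by $O(\alpha M^{-1/2})$. This bound holds with respect to $\partial_\tau$ at fixed $y$, together with $Q^{-2}\partial_y$ for $\psi_2$ and $Q^{-1}\partial_y$ for the others.

\smallskip
\emph{Step 2: the interaction.} A \emph{profile} is a real finite sum $U=\sum_{m\in\Lambda}U_m(\tau,x)e^{im\cdot\theta}$. Estimates for a profile refer to its coefficients, and until Step 4 they are with respect to $Q^{-2}\partial_\tau$ and $Q^{-2}\partial_x$. Put $z=z_1+\dots+z_5$. We seek $P=z+U$, and set
\[
G=f(z+U)-\sum_if(z_i).
\]
The $m$th coefficient of $M^{-2}(\Res(P)-\sum_i\Res(z_i))$ is
\begin{equation}\label{eq:prof}
iM\Omega_mU_m+\bigl(\partial_\tau-3(m\cdot k)^2\partial_x\bigr)U_m+B_m,
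\end{equation}
where
\[
B_m=M^{-1}\bigl(3i(m\cdot k)\partial_x^2+M^{-1}\partial_x^3\bigr)U_m+M^{-1}\bigl(i\,m\cdot k+M^{-1}\partial_x\bigr)G_m .
\]
Likewise we seek $\wt P=z+\zeta+\wt U$, and define $\wt G,\wt B$ with $z_1+\zeta$ in place of $z_1$. Put $\Delta=\wt U-U$.

Choose $C_2\ge2$ so that distinct packets overlap only in $x\le C_2\ell$. Choose $C_3\ge2$ so that the part of each packet lying in $x\le C_2\ell$ is supported in
\[
\Gamma=\{x\le C_2\ell,\ \ \tau\ge-C_3\ell,\ \ x+3\tau\le C_3\ell\}.
\]
Set $\tau_*=4C_3\ell$ and $t_2=\tau_*/M^2$. Starting from $U=\wt U=w$, iterate as follows:
\begin{align}
U_m^{\rm new}&=-(iM\Omega_m)^{-1}\bigl[(\partial_\tau-3(m\cdot k)^2\partial_x)U_m+B_m\bigr], && m\ne0,\pm e_i,\label{eq:it1}\\
U_m^{\rm new}&=-\int_{-\tau_*}^\tau B_m\bigl(\tau',x+c_i(\tau-\tau')\bigr)\,d\tau', && m=\pm e_i,\label{eq:it2}\\
U_0^{\rm new}&=w+\int_\tau^{\tau_*}B_0\,d\tau',\qquad \Delta_0^{\rm new}=-\int_{-\tau_*}^\tau(\wt B_0-B_0)\,d\tau'.\label{eq:it3}
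\end{align}
The nonzero modes of $\wt U$ are updated by \eqref{eq:it1}--\eqref{eq:it2} with tildes. Note that $U_0$ is prescribed at the final time, and $\Delta_0$ at the initial time.

Only finitely many modes occur, and the divisors are nonzero by Lemma~\ref{lem:res}. The iterates are $O(1)$, and each step gains $\ell Q^4/M$. After enough steps, \eqref{eq:prof} and its counterpart for $\wt U$ are negligible. So are the residuals of $P$ and $\wt P$, by Lemma~\ref{lem:packet}.

\smallskip
\emph{Step 3: supports.} The statements in this step hold for all iterates, with or without tildes. By induction, $U$ and $G$ are supported in $-C\ell\le x\le C_2\ell$, and their nonzero modes are supported in $\Gamma$. Indeed, $G$ vanishes where $U=0$ and no packets overlap, and $\Gamma$ is invariant under forward motion along the characteristics in \eqref{eq:it2}. It follows that $\Delta$ and $\wt G-G$ vanish for $\tau<-C_3\ell$.

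In the late region
\[
\mathcal D=\{\tau_*/2\le\tau\le\tau_*,\ x\ge-3Q\}
\]
there are no packets and no nonzero modes. By \eqref{eq:it3}, $U_0$ and $\Delta_0$ are polynomials in $\tau$ of bounded degree there. Moreover, $U_0$ is there just a Picard iterate of \eqref{eq:main} with final value $w$.

We claim next that
\begin{equation}\label{eq:right}
U_0=G_0=0\qquad\text{for } x>L+1 .
\end{equation}
The packets $z_2$ and $z_3$ are supported in the strips
\[
\Sigma_2=\{|y_2|\le Q^{-2}\},\qquad \Sigma_3=\{-2Q\le y_3/\gamma\le L\}.
\]
These are disjoint in $x>L+1$, because $y_3=\gamma x+(c_3/c_2)y_2$. For $i=2,3$, let $\Lambda_i$ be the set of modes whose coordinates in the basis $\{e_j\}_{j\ne i}$ have odd sum. This set contains neither $0$ nor $\pm e_i$.

In $\{x>L+1\}\setminus\Sigma_i$, only modes in $\Lambda_i$ occur. This is true of $z$ and of $w$. If it is true of $U$, it is true of $G$, since $f$ is odd. The update \eqref{eq:it1} is local. In \eqref{eq:it2} with $m=\pm e_i$, the backward characteristic stays in $\{x>L+1\}\setminus\Sigma_i$, where the source vanishes. Finally, $B_0=0$ in all of $x>L+1$, since each point there lies outside one of the two strips. This completes the induction and proves \eqref{eq:right}.

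\smallskip
\emph{Step 4: sizes.} Let $V=\partial_\tau-c_2\partial_x$, so that $Vy_2=0$. In the region $x\ge-3Q$, all estimates from now on hold in the stronger sense
\begin{equation}\label{eq:strong}
\text{with respect to }\ Q^{-1}V\ \text{ and }\ Q^{-2}\partial_x .
\end{equation}
To see this, note that the bounds $w=O(1)$, $z=O(\alpha)$, $z_1=O(A)$ and $\zeta=O(\sigma A)$ hold in this sense. The iteration at a point uses no values to the left of that point. The integrals from $-\tau_*$ commute with $V$, since their integrands vanish near $-\tau_*$. The remaining integral produces boundary terms at $\tau_*$. By Step 3 these are differential polynomials in $w$, on which $\partial_x$ costs only $Q$.

Put $\mu=M^{-1+\delta}Q$. We claim that all iterates satisfy
\begin{equation}\label{eq:sizes}
U-w=O(\mu\alpha),\quad U_{\pm e_1}=O(\mu A),\quad \Delta=O(\mu\sigma A),\quad \Delta_0=O(Q^{-4}\mu\sigma A^2).
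\end{equation}
Let $\omega=\one_{|x|\le Q}+\alpha^2$. The integral of $M^{-1}\omega$ along a characteristic in \eqref{eq:it2} is at most $C(Q+\alpha^2\ell)/M\le C\mu$. Since $f$ vanishes to third order at zero, the inductive hypothesis gives
\[
G_m=O(\alpha\omega)\ \ (m\ne0),\qquad G_{\pm e_1}=O(A\omega),\qquad \wt G-G=O(\sigma A\omega).
\]
For the middle bound, expand $G$ in $w$, $U-w$ and the $z_i$. A monomial with a factor $z_1$ or $U-w$ is $O(A\omega)$, since $\mu\alpha\le A$. Any other monomial that contributes to the mode $\pm e_1$ contains all of $z_2,\dots,z_5$. It is therefore $O(\alpha^4\one_{|x|\le Q}+\alpha^5)=O(A\omega)$.

These bounds reproduce \eqref{eq:sizes} for the modes $\pm e_i$, because the terms of $B$ that are linear in $U$ gain $\ell Q^4/M$. The update \eqref{eq:it1} gains $M^{-2}$ on $G$ and $Q^2/M$ on $U$, which is more than enough. For the zero modes, $B_0=M^{-2}\partial_x(\partial_x^2U_0+G_0)$ gives
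\[
U_0-w=O(\ell M^{-2}Q^6),\qquad \Delta_0=O(\ell M^{-2}Q^2\sigma A).
\]
By \eqref{eq:par}, $\ell M^{-2}Q^6\le\mu A$. This proves \eqref{eq:sizes}. Assertions (a) and (c), and the part of (b) concerning $P$, now hold for every $a$ as in Step 1.

\smallskip
\emph{Step 5: the wave left behind.} By \eqref{eq:it3}, the last iterate satisfies $\Delta_0=\partial_xH$, where
\[
H(\tau,x)=-M^{-2}\int_{-\tau_*}^\tau\bigl(\partial_x^2\Delta_0+\wt G_0-G_0\bigr)\,d\tau'
\]
and the integrand is taken from the previous iterate. We compute $H$ in $\mathcal D$. By \eqref{eq:right} it vanishes for $x>L+1$, so let $|x|\le3Q$. At such points $z_2,\dots,z_5$ vanish unless $|\tau'|\le CQ$.

The profiles $f(z_1+\zeta)$ and $f(z_1)$ have no zero mode. Hence
\[
\wt G_0-G_0=\bigl(f'(z+U)(\zeta+\Delta)\bigr)_0+O(\sigma^2A^2).
\]
We replace the first term by $(f'(w+z)\zeta)_0$. For $|\tau'|\le CQ$, the error is $O(\mu\sigma A)$ by \eqref{eq:sizes}. At other times $z=z_1$, and therefore
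\begin{gather*}
f'(z+U)=f'(w)+O(A),\\
f'(z+U)-f'(w+z)=f''(w)(U-w)+O(\mu A).
\end{gather*}
The error is then
\[
f'(w)\Delta_0+f''(w)\bigl((U-w)\zeta\bigr)_0+O(\mu\sigma A^2)=O(\mu\sigma A^2).
\]
Here we used the bound on $U_{\pm e_1}$, and the fact that the modes of $\zeta$ other than $\pm e_1$ are $O(M^{-2}\sigma A)$. Also $\partial_x^2\Delta_0=O(\mu\sigma A^2)$. Dropping the higher harmonics from $z$ and $\zeta$ causes a further error $O(M^{-2}\sigma A)$. Since $A\ell=Q$, the time integral of all these errors is $O(\mu Q\sigma A)$.

A sum of at most five vectors $\pm e_i$ vanishes in $\Lambda$ only if its terms cancel in pairs or it equals $\pm(e_1+\dots+e_5)$. So three kinds of terms remain.

The first is $2f''(w)A^2\re(\bar\Psi p)$, evaluated at
\[
S=S_*+3A^2\tau'/M,\qquad Y=A(x+3\tau'),\qquad X=Y/Q .
\]
By \eqref{eq:p}, its mean in $Y$ contributes $O(\sigma^2A^2\ell)$ to the integral. The rest has mean zero in $Y$ and vanishes near both ends of the interval of integration. Each integration by parts in $\tau'$ gains $Q^{-1}$, so its integral is $O(M^{-j})$ for every $j$.

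Terms of the second kind have the factors $w$, $\zeta$, $z_1$ and $z_i^2$. They are
\[
O\bigl(\sigma A^2(A^2+\alpha^2\one_{|\tau'|\le CQ})\bigr),
\]
and their integral is $O(\sigma AQ(A^2+A\alpha^2))$. Each of $\mu$, $\sigma$, $A^2$ and $A\alpha^2$ is at most $M^{-1+3\delta}=\alpha^4Q^{-10}$. Thus all the contributions so far are $O(\sigma A\alpha^4Q^{-9})$.

The third kind is the five-wave term in $5\beta z^4\zeta$, namely
\[
240\beta\re\bigl(Ap\,\psi_2\psi_3\psi_4\psi_5\bigr).
\]
It is supported in $\Sigma_2$. There, for $|x|\le3Q$, the cutoffs in $\psi_4$ and $\psi_5$ equal one. Also $p=\sigma[(1-i)e^{-iS_*}+O(Q^{-1})]$ by \eqref{eq:p}, and $a(y_3/\gamma)=a(x)+O(Q^{-1})$. So this term equals
\[
240\sqrt2\,\beta\sigma A\alpha^4\bigl[b(Q^2y_2)a(x)+O(Q^{-1}\one_{\Sigma_2})\bigr].
\]
Integrating, we obtain in $\mathcal D$
\begin{equation}\label{eq:out}
H=\kappa\bigl(a+O(Q^{-1})\bigr),\qquad \kappa=-240\sqrt2\,\beta c_2^{-1}M^{-2}\sigma A\alpha^4Q^{-2}.
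\end{equation}
In particular $|\kappa|\ge M^{-6}$ for large $M$.

We have proved \eqref{eq:out} in the sense of \eqref{eq:strong}. In $\mathcal D$, each function $V^j(H-\kappa a)$ is a polynomial in $\tau$ of bounded degree. By Markov's inequality for polynomials, its $\tau$ derivatives obey the same bound as the function itself. Since $c_2\partial_x=\partial_\tau-V$, it follows that \eqref{eq:out} also holds with respect to $Q^{-1}\partial_x$. The error is thus as smooth as $a$.

\smallskip
\emph{Step 6: the choice of $a$.} On $x\ge-3Q$ put $\mathcal E[a]=\kappa^{-1}H(\tau_*,\cdot)-a$. With respect to $Q^{-1}\partial_x$, we know that $\mathcal E[a]=O(Q^{-1})$ whenever $a=O(1)$. The map $\mathcal E$ is a real polynomial in $a$ of bounded degree, since it was built from finitely many products and linear operations. If $a$ and $a'$ are as in Step 1, Markov's inequality in $\lambda\in[0,1]$ therefore gives
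\[
\mathcal E[a+\lambda a']-\mathcal E[a]=O(\lambda Q^{-1}).
\]
Let $\chi_+$ equal $\chi$ on $(-\infty,0]$ and $1$ on $[0,\infty)$. Define
\[
a_0=0,\qquad a_{j+1}=\chi_+(x/Q)\bigl(\kappa^{-1}g-\mathcal E[a_j]\bigr).
\]
Since $\kappa^{-1}g=O(1)$, we have $a_j=O(1)$ and $a_{j+1}-a_j=O(Q^{-j})$. By \eqref{eq:right}, $a_j$ is supported in $[-2Q,Q+j]$, as Step 1 requires. For $a=a_j$ and $x\ge-Q$,
\[
H(\tau_*,\cdot)-g=\kappa(a_j-a_{j+1}).
\]
This is negligible for large $j$, which proves (b).
\end{proof}

\subsection{The packets before the collision}

We now follow all the waves backward through the amplification stage.

\begin{lemma}\label{lem:back}
The functions $P,\wt P$ of Lemma~\ref{lem:coll} extend continuously to $[-t_1,t_2]\times\R$, with negligible residuals and with supports in $|x|\le M^2$. The extensions are smooth for $t\le-t_2$, and there $\wt P=P+\zeta$. Both are $O(1)$ with respect to $M^{-1}\partial_x$. For large $M$, both satisfy
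\begin{equation}\label{eq:backest}
\begin{gathered}
\int_{-t_1}^{t_2}\norm{PP_x}_{L^\infty}dt\le2K\log M,\\
\sup_t\norm{P(t)-w}_{L^\infty}+\norm{P(-t_1)-w}_{H^s}\le Q^{-1}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
On $[-t_1,-t_2]$ we take $P=W+z_1+\dots+z_5$, with $z_1$ given by Lemma~\ref{lem:amp}. The function $W$ is obtained by iterating
\[
W\longmapsto W_0-\int_{-t_2}^t\bigl(W_{xxx}+f(W)_x\bigr)\,dt' .
\]
With respect to $Q^{-2}\partial_x$, each step gains $t_1Q^6=O(Q^{-14})$. The iteration is local in $x$. So $W$ is supported where $W_0$ is, and
\begin{equation}\label{eq:W}
W-w=O\bigl(Q^{-14}\one_{|x|\le Q}+M^{-1}\one_{|x|\le C\ell}\bigr).
\end{equation}

The other four packets disperse on this time scale. Let $n=k_iM$ with $i\ge2$. We use the usual vector field for the Schr\"odinger equation (see, e.g., \cite{HN}),
\[
J=y-6int\,\partial_y=e^{i\phi}(-6int\,\partial_y)e^{-i\phi},\qquad \phi=-\frac{y^2}{12nt}.
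\]
It commutes with $\partial_t+3in\partial_y^2$ and satisfies $[\partial_y,J]=1$. On monomials of charge one it obeys the Leibniz rule, with a minus sign on the conjugated factors. Write $O_2$ for bounds with respect to $Q^{-1}J$ and $Q^{-2}\partial_y$ that are measured in $L^2_y$. By Lemma~\ref{lem:coll}(a), $\psi_i(-t_2)=O_2(\alpha Q^{1/2})$. The inequality $\norm{v}_{L^\infty}^2\le2\norm{v}_{L^2}\norm{v_y}_{L^2}$, applied to $\psi$ and to $e^{-i\phi}\psi$, shows that
\begin{equation}\label{eq:decay}
\psi=O_2(m)\quad\Longrightarrow\quad \psi=O\bigl(mQ(1+M|t|)^{-1/2}\bigr).
\end{equation}

Iterate Duhamel's formula for \eqref{eq:env} backward from $-t_2$, using the unitary group of $\partial_t+3in\partial_y^2$, in the class $O_2(\alpha Q^{1/2})$. The term $\psi_{yyy}$ gains $t_1Q^6$. In the nonlinear terms, put one factor in $L^2$ and apply \eqref{eq:decay} to the others. Up to logarithms, they gain
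\begin{equation}\label{eq:gain}
M\int_{-t_1}^{0}\frac{\alpha^2Q^3}{1+M|t|}\,dt=O(\alpha^2Q^3).
\end{equation}
So the iteration solves \eqref{eq:env} up to a negligible error.

Since $y=J+6int\,\partial_y$, each power of $y$ costs at most $Q+M|t|Q^2$. This is at most $CA\cdot M^2|t|$, because $M^2|t|\ge2\ell$. Hence $\psi_i$ and its derivatives are $O(M^{-j})$ for every $j$ in $|y|\ge M^2|t|$. We may therefore multiply $\psi_i$ by $\chi(y/(M^2|t|))$. This leaves $\psi_i(-t_2)$ unchanged, and the error in \eqref{eq:env} remains negligible.

Now $W$ is supported in $x\le3Q$, the packet $z_1$ in $2|\tau|\le x\le4|\tau|$, and $z_i$ in $|x-c_i|\tau||\le2|\tau|$ for $i\ge2$. These six supports are disjoint and lie in $|x|\le M^2$. The residual of $P$ is thus the sum of six negligible residuals. The same holds for $\wt P=P+\zeta$.

By \eqref{eq:Psi} and \eqref{eq:p}, the first packet contributes at most $(4+o(1))MA^2t_1\le(\frac43+o(1))K\log M$ to the integral in \eqref{eq:backest}. The other packets contribute $o(1)$ by \eqref{eq:gain}, and $W$ contributes $O(t_1Q^2)=o(1)$. The interval $[-t_2,t_2]$ contributes $O(Mt_2)=o(1)$.

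The $L^\infty$ bound follows from Lemma~\ref{lem:coll}(c), \eqref{eq:W} and \eqref{eq:decay}. By \eqref{eq:W}, $\norm{W-w}_{H^1}=O(Q^{-11})$. Interpolating between $L^2$ and $H^1$, the $H^s$ norm of the packets at time $-t_1$ is
\[
O\bigl(M^s(A\ell^{1/2}+\alpha Q^{1/2})\bigr)=O(M^{s-1/4+\delta}Q^{1/2})=O(Q^{-9}).
\]
This is the only place where $s<1/4$ is used.
\end{proof}

\section{Non-uniqueness}\label{sec:non}

We return to a flux satisfying \eqref{eq:flux}. Fix $0<\rho_1<\rho_0$ and $\rho\ge\rho_1+1$. Keep $s,\delta,K$ as in Section~\ref{sec:approx}, and fix an integer $R\ge C_1K+50$ as in Lemma~\ref{lem:stab}.

\begin{definition}
A pair $(w,\wt w)$ of smooth real functions supported in $[-N^2,N^2]$ is \emph{$N$-admissible} if $\wt w-w=g_x$ for some $g$ supported in the same interval, and
\[
\norm{g}_{L^\infty}\le N^{-K},\qquad \norm{\partial_x^Rw}_{L^\infty}+\norm{\partial_x^R\wt w}_{L^\infty}\le N^{2R}.
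\]
A function $v$ is \emph{$N$-close} to $w$ if $\norm{v-w}_{L^2(x>-2N^2)}\le N^{-R}$.
\end{definition}

\begin{lemma}\label{lem:step}
There is $N_*$ with the following property. Let $N\ge N_*$, let $M=N^{40/\delta}$, and let $(w,\wt w)$ be $N$-admissible with $\norm{w}_{L^\infty}\le\rho_1$. Then there are an $M$-admissible pair $(w_+,\wt w_+)$ and a time $0<h\le1/N$ such that:
\begin{enumerate}
\item[(i)] $w_+-w$ and $\wt w_+-w$ have norm at most $1/N$ in both $H^s$ and $L^\infty$.
\item[(ii)] Let $u$ be a smooth solution with $\norm{u(0)}_{L^2}\le\rho$. If $u(0)$ is $M$-close to $w_+$, then $u(h)$ is $N$-close to $w$. If $u(0)$ is $M$-close to $\wt w_+$, then $u(h)$ is $N$-close to $\wt w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $Q=N^4$ and $N^{-K}=M^{-6}$. Fix a real $\eta\in C_c^\infty(-1,1)$ with integral one and vanishing moments of orders $1,\dots,R$. Let a star denote convolution with $Q\eta(Q\,\cdot)$. By Taylor's formula,
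\begin{equation}\label{eq:moll}
\norm{w_*-w}_{H^1}+\norm{\wt w_*-\wt w}_{H^1}\le CN\cdot Q^{1-R}N^{2R}=CN^{5-2R}.
\end{equation}
The functions $w_*,g_*$ satisfy the hypotheses of Lemma~\ref{lem:coll}, with constants depending only on $\rho_1$ and $\eta$. In particular, all constants below are independent of the pair $(w,\wt w)$.

Let $P,\wt P$ be given by Lemmas~\ref{lem:coll} and~\ref{lem:back}, with all negligible errors $O(M^{-R-2})$. By \eqref{eq:backest}, their values lie in $(-\rho_0,\rho_0)$ for large $N$. So their residuals are the same for $f$ as for the polynomial $u^3+\beta u^5$. Set
\[
h=t_1+t_2,\qquad w_+=P(-t_1),\qquad \wt w_+=\wt P(-t_1)-\eta\int_\R\zeta(-t_1,x)\,dx .
\]
The function $\zeta(-t_1)$ consists of nonzero harmonics of $e^{iMx}$. Their amplitudes are $O(AM^{-K-1})$ with respect to $\partial_x$ and are supported in an interval of length $4\ell$. By integration by parts, $\int\zeta(-t_1,x)\,dx=O(M^{-j})$ for every $j$. The difference $\wt w_+-w_+$ has integral zero and $L^1$ norm $O(QM^{-K-1})$. Its primitive is therefore supported in $[-M^2,M^2]$ and bounded by $M^{-K}$. The $R$th derivatives of $w_+$ and $\wt w_+$ are $O(M^R)$. Hence the new pair is $M$-admissible.

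We have $h=O(M^{-2\delta})\le1/N$, and (i) follows from \eqref{eq:backest} and \eqref{eq:moll}. After a shift in time, Lemma~\ref{lem:stab} applies to $P$ and to $\wt P$. It places $u(h)$ within $M^{-R/2}$ of $P(t_2)$, respectively $\wt P(t_2)$, in $L^2(x>-M^2)$. On $x>-2N^2\ge-Q$, Lemma~\ref{lem:coll}(b) identifies these functions with $w_*$ and $\wt w_*$, up to $M^{-R}$ in $L^2$. Together with \eqref{eq:moll}, this proves (ii).
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $f$ satisfy \eqref{eq:flux}, let $0\le s<1/4$, and let $\varepsilon>0$. Let $w\in C_c^\infty(\R)$ be real with $\norm{w}_{L^\infty}<\rho_0$. Then there are $u_0\in H^s(\R)\cap L^\infty(\R)$ with $\norm{u_0-w}_{H^s}<\varepsilon$, a time $0<T<\varepsilon$, and Kato solutions $u^\lambda$, $0\le\lambda\le1$, of \eqref{eq:main} with datum $u_0$, such that:
\begin{enumerate}
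\item[(i)] The functions $u^\lambda(T)$ are pairwise distinct.
\item[(ii)] Each $u^\lambda$ is the limit, in the sense of Lemma~\ref{lem:compact}, of smooth solutions whose data lie in $C_c^\infty(\R)$ and converge to $u_0$ in $H^s\cap L^\infty$.
\end{enumerate}
In particular, for $f(u)=u^3-u^5$ such data are dense in $H^s(\R)$.
\end{theorem}

\begin{proof}
Choose $\norm{w}_{L^\infty}<\rho_1<\rho_0$ and $\rho=\rho_1+\norm{w}_{L^2}+1$. Fix a nonzero real $\phi\in C_c^\infty(-1,1)$ with $|\phi|\le1$. For large $N_0$, the pair
\[
w_0=w,\qquad \wt w_0=w+N_0^{-K}\phi'
\]
is $N_0$-admissible. Put $N_{j+1}=N_j^{40/\delta}$, and take $N_0\ge N_*$ so large that
\[
\sum_jN_j^{-1}<\min\{\varepsilon,\ 1,\ \rho_1-\norm{w}_{L^\infty}\}.
\]
Lemma~\ref{lem:step} can then be applied indefinitely. It gives $N_j$-admissible pairs $(w_j,\wt w_j)$ and times $h_j\le1/N_j$. By part (i) of that lemma, $w_j$ and $\wt w_j$ converge in $H^s\cap L^\infty$ to the \emph{same} function $u_0$, and $\norm{u_0-w}_{H^s}<\varepsilon$. All of them have $L^2$ norm at most $\rho$. The times $T_j=h_0+\dots+h_{j-1}$ increase to some $T<\varepsilon$.

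Let $u_j,\wt u_j$ be the smooth solutions with data $w_j,\wt w_j$. Apply Lemma~\ref{lem:step}(ii) on successive intervals of lengths $h_{j-1},\dots,h_0$, using conservation of the $L^2$ norm. We find that, for every $j$, $u_j(T_j)$ is $N_0$-close to $w_0$ and $\wt u_j(T_j)$ is $N_0$-close to $\wt w_0$. Define the weakly continuous functional
\[
\mathcal F(v)=N_0^K\norm{\phi'}_{L^2}^{-2}\int(v-w)\phi'\,dx .
\]
Then $\mathcal F(w_0)=0$ and $\mathcal F(\wt w_0)=1$. Since $R>K$, for large $N_0$ we get
\[
\mathcal F(u_j(T_j))\le\tfrac13,\qquad \mathcal F(\wt u_j(T_j))\ge\tfrac23\qquad\text{for all } j.
\]

Let $0\le\lambda\le1$. By continuous dependence and the intermediate value theorem, some convex combination of $w_j$ and $\wt w_j$ has a smooth solution $u_j^\lambda$ with $\mathcal F(u_j^\lambda(T_j))=(1+\lambda)/3$. These data converge to $u_0$ in $H^s\cap L^\infty$. By Lemma~\ref{lem:compact}, a subsequence of $u_j^\lambda$ converges to a Kato solution $u^\lambda$ with datum $u_0$. The weak convergence is uniform in time and $T_j\to T$, so
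\[
\mathcal F(u^\lambda(T))=(1+\lambda)/3 .
\]
Hence the functions $u^\lambda(T)$ are distinct.
\end{proof}

\begin{remark}
For $0\le s<1/4$, the solution map on $C_c^\infty(\R)$ therefore has no extension that is continuous at $u_0$ from $H^s(\R)$ into $\mathcal D'((0,\varepsilon)\times\R)$. For $f(u)=u^3$ a continuous extension exists \cite{HKV}. In that case Lemma~\ref{lem:amp} still holds, but the coefficient $\kappa$ in \eqref{eq:out} is zero.
\end{remark}

\begin{remark}
We do not follow the packets after they have passed to the left. So we do not claim that $u^\lambda(t)$ stays in $H^s$ when $s>0$, or that the energy inequality in \eqref{eq:kato} is an equality. The focusing sign of the cubic term is needed in Lemma~\ref{lem:amp}, and the defocusing case is not settled here.
\end{remark}

\section{Numerical schemes}\label{sec:num}

Consider any numerical method for \eqref{eq:main}, and let $S_{\Delta x}v$ be its output for the datum $v$. Assume only that the method converges for smooth data, in the sense that $S_{\Delta x}v$ tends to the smooth solution in $L^2_{\rm loc}$ for every $v\in C_c^\infty(\R)$. Let $u_0$ and $u^\lambda$ be as in Theorem~\ref{thm:main}. By part (ii) and a diagonal argument, for each $\lambda$ there are $\Delta x_j\to0$ and $v_j\to u_0$ in $H^s\cap L^\infty$ such that
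\[
S_{\Delta x_j}v_j\longrightarrow u^\lambda\quad\text{in }L^2_{\rm loc}.
\]
Alternating between two values of $\lambda$ gives numerical solutions whose data converge strongly but which have no limit.

For KdV, the uniqueness theory can be used to identify the subsequential limits found in \cite{HKR,DKR}. For the fluxes \eqref{eq:flux}, no scheme of any order converges for all $L^2$ data independently of how those data are approximated. Passing to a subsequence is then unavoidable.

\end{document}
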